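\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Asymptotic cones of Ricci shrinkers\\ without curvature assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the weighted heat kernel of an arbitrary Ricci shrinker travels along minimizing geodesics towards a minimum point of the potential. This gives a triangle comparison theorem whose error term involves only the dimension and a logarithm of the distance. We use it to attach a canonical metric cone to every noncompact shrinker. The cone is a $1$-Lipschitz retract of every blow-down limit, and its points are the large time limits of the heat kernel. As applications, every shrinker of Euclidean volume growth has a unique measured tangent cone at infinity, and a Gromov--Hausdorff tangent cone, if one exists, is unique as soon as $R/f$ satisfies a Dini condition.
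\end{abstract}

\tableofcontents

\section{Introduction}
By a Ricci shrinker we mean a complete connected Riemannian manifold $(M^n,g)$ together with a smooth function $f$ such that
\begin{equation}\label{sol}
Rc+\operatorname{Hess}f=\frac12 g,\qquad R+|\nabla f|^2=f.
\end{equation}
The second identity fixes the additive constant in $f$, and the entropy $\boldsymbol\mu$ is given by $e^{\boldsymbol\mu}=(4\pi)^{-n/2}\int_Me^{-f}dv$. We fix a minimum point $p$ of $f$ and write
\[
r=d(p,\cdot),\qquad \rho=2\sqrt f,\qquad \Lambda(s)=\ln(e+s).
\]
The letter $C$ denotes positive constants depending only on $n$.

The geometry of a shrinker at infinity describes the associated Ricci flow at its singular time. A basic question is whether the blow-downs $(M,\lambda^{-1}d,p)$ approach a single metric cone as $\lambda\to\infty$. Munteanu--Wang \cite{MW} obtained a smooth cone when $Rc\to0$ at infinity. Li--Zhang proved uniqueness of the tangent space at infinity for four-dimensional shrinkers with bounded scalar curvature \cite{LZ1}. They also proved uniqueness of the tangent cone for K\"ahler shrinkers, whose scalar curvature they showed to be bounded \cite{LZ2}. On a general shrinker one only knows $0\le R\le f$. Even $R=o(f)$ is open; B.~Wang and J.~Wang \cite{WW} derived it from the hypothesis $|\nabla R|=o(f^{3/2})$. The purpose of this paper is to construct the cone with no assumption on the curvature.

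Our tool is the heat kernel $H_f$ of $\Delta_f=\Delta-\langle\nabla f,\nabla\cdot\rangle$, which is studied in \cite{WW}. Put
\[
d\nu_{x,t}(y)=H_f(x,y,t)e^{-f(y)}dv(y).
\]
By the work of Bamler \cite{Ba} and Li--Wang \cite{LW2}, this probability measure is concentrated around an $H_n$-center. As pointed out in \cite{WW}, that theory does not say where the center lies. Our first result locates it.

For $x\in M$ and $\theta\in[0,1]$ let $x_\theta=\gamma(\theta)$, where $\gamma:[0,1]\to M$ is a minimizing geodesic from $p$ to $x$. All estimates hold for every choice of $\gamma$. Set
\[
E_\theta(q,x)=\theta\, d^2(q,x)+(1-\theta)\rho^2(q)-\theta(1-\theta)\rho^2(x).
\]

\begin{theorem}\label{T1}
For any Ricci shrinker, $x,q\in M$, $t>0$ and $\theta=e^{-t/2}$,
\begin{align}
\int_Md^2(q,y)\,d\nu_{x,t}(y)&\le E_\theta(q,x)+C(1-\theta)\Lambda\big(r(q)+\theta r(x)\big),\label{mom}\\
\int_Md^2(x_\theta,y)\,d\nu_{x,t}(y)&\le C(1-\theta)\Lambda\big(\theta r(x)\big).\label{track}
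\end{align}
\end{theorem}

On the Gaussian shrinker, $E_\theta(q,x)=|q-\theta x|^2$ and the left side of \eqref{mom} equals $|q-\theta x|^2+2n(1-\theta^2)$. So the main term is exact. Since the heat flow contracts distances, Theorem \ref{T1} turns into a statement about geodesic triangles.

\begin{theorem}\label{T2}
For any Ricci shrinker, $x,y,q\in M$ and $\theta\in(0,1]$,
\begin{align}
d(x_\theta,y_\theta)&\le\theta\, d(x,y)+C\sqrt{\Lambda\big(\theta r(x)+\theta r(y)\big)},\label{ca}\\
d(q,x_\theta)&\le\sqrt{\max\{E_\theta(q,x),0\}}+C\sqrt{\Lambda\big(r(q)+\theta r(x)\big)}.\label{cb}
\end{align}
\end{theorem}

With $r$ in place of $\rho$ and without the error terms, these are the inequalities of a $\mathrm{CAT}(0)$ space. Thus, seen from $p$, a shrinker has nonpositive curvature on large scales. This leads to our main result. By a \emph{blow-down limit} we mean an ultralimit of $(M,\lambda_i^{-1}d,p)$ with $\lambda_i\to\infty$. This includes every proper pointed Gromov--Hausdorff limit of such a sequence.

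\begin{theorem}\label{T3}
Let $(M^n,g,f)$ be any noncompact Ricci shrinker. For any two unit speed rays $\gamma_1,\gamma_2$ from $p$ there is a number $\angle=\angle(\gamma_1,\gamma_2)\in[0,\pi]$ such that
\begin{equation}\label{cos}
\lim_{s\to\infty}\frac{d(\gamma_1(as),\gamma_2(bs))}{s}=\sqrt{a^2+b^2-2ab\cos\angle}\qquad\text{for all }a,b\ge0.
\end{equation}
Identifying rays at angle zero gives a complete metric space $(\Sigma,\angle)$. The metric cone $(Z,d_Z,o)$ over $\Sigma$ is a geodesic space. Every blow-down limit of $M$ is contractible and contains an isometric copy of $Z$. It retracts onto this copy by a $1$-Lipschitz map that preserves the distance to the base point.
\end{theorem}

The cone can also be read off from $H_f$, and so it does not depend on $p$. Let $P_t=e^{t\Delta_f}$, and let $W_2$ be the Wasserstein distance. An \emph{eternal flow} is a family of probability measures $(\nu_t)_{t\in\mathbb R}$ with $\nu_{t+s}=P_s^*\nu_t$ for all $s>0$.

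\begin{theorem}\label{T4}
On any noncompact Ricci shrinker, each $z\in Z$ determines an eternal flow $(\nu^z_t)$, and
\begin{equation}\label{wz}
d_Z(z,w)=\lim_{t\to-\infty}e^{t/2}\,W_2(\nu^z_t,\nu^w_t).
\end{equation}
These flows are exactly the limits of $\nu_{x_i,t_i+t}$ with $t_i\to\infty$ and $e^{-t_i/2}r(x_i)$ bounded. Every eternal flow equals $\int_Z\nu_t^z\,dm(z)$ for a unique probability measure $m$ on the $\sigma$-algebra generated by the maps $z\mapsto\nu^z_t$.
\end{theorem}

We then turn to convergence of the blow-downs. For Euclidean volume growth, measured convergence needs no further hypothesis.

\begin{theorem}\label{T5}
Let $(M^n,g,f)$ be a Ricci shrinker with $\limsup_{a\to\infty}a^{-n}|B(p,a)|>0$. Then $Z$ contains a nonempty open subcone $Z_{\rm reg}$ which is a smooth Riemannian $n$-manifold, with volume measure $v_\infty$, such that
\[
(M,\lambda^{-1}d,\lambda^{-n}dv,p)\longrightarrow(\overline{Z_{\rm reg}},d_Z,v_\infty,o)\qquad\text{as }\lambda\to\infty
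\]
in the pointed measured Gromov sense of \cite{GMS}. The convergence is smooth on $Z_{\rm reg}$.
\end{theorem}

For arbitrary volume growth we get Gromov--Hausdorff uniqueness under a condition slightly stronger than $R=o(f)$. It holds, for instance, if $R\le f/(\ln f)^3$ outside a compact set.

\begin{theorem}\label{T6}
Let $(M^n,g,f)$ be a noncompact Ricci shrinker, and suppose that $\eta(s):=\sup_{\{\rho\ge s\}}R/f$ satisfies $\int_1^\infty\sqrt{\eta(s)}\,\frac{ds}s<\infty$. Then the following are equivalent.
\begin{enumerate}
\item[(a)] For one sequence $\lambda_i\to\infty$, the spaces $(M,\lambda_i^{-1}d,p)$ have a proper pointed Gromov--Hausdorff limit.
\item[(b)] $\Sigma$ is compact.
\item[(c)] $Z$ is proper, and $(M,\lambda^{-1}d,p)\to(Z,d_Z,o)$ in the pointed Gromov--Hausdorff sense as $\lambda\to\infty$.
\end{enumerate}
\end{theorem}

Finally, along minimizing geodesics from $p$ the bound $R\le f$ improves on average from quadratic to logarithmic growth.

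\begin{theorem}\label{T7}
Let $\gamma:[0,2s]\to M$ be a unit speed minimizing geodesic from $p$ in any Ricci shrinker. Then
\[
\frac1s\int_s^{2s}R(\gamma(u))\,du\le C\Lambda(s).
\]
\end{theorem}

Two questions are left open. We do not prove that $R=o(f)$ holds pointwise on every shrinker. We also do not prove that the blow-downs are always Gromov--Hausdorff precompact. The latter would imply that every shrinker has finitely many ends, since rays in different ends make angle $\pi$.

Several ideas come from earlier work. The use of the second variation formula to control $f$ is due to Cao--Zhou \cite{CZ} and Haslhofer--M\"uller \cite{HM}. Lemma \ref{lap} starts from the weighted Laplacian comparison, as in Wei--Wylie \cite{WeW}. Its conclusion is an approximate evolution variational inequality in the sense of \cite{AGS}. The closest precedent is \cite[Section 5]{LZ2}, where the cone structure in the K\"ahler case is obtained from an entropy evolution inequality. The passage from comparison to a cone follows the construction of the Tits boundary \cite{BH}. The smoothness in Theorem \ref{T5} rests on estimates of Li--Wang \cite{LW1,LW2}, which are stated in Section \ref{sA}.

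\subsection*{Organization of the paper}
Section 2 collects standard facts. Sections 3 and 4 prove the moment estimates and the triangle comparison. In Section 5 we construct the cone, and in Section 6 we identify it with the limits of the heat kernel. Sections 7 and 8 contain the two uniqueness theorems. Section 9 treats the scalar curvature.

\section{Preliminaries}
By \cite{Ch}, $R\ge0$. Hence $|\nabla\rho|^2=1-R/f\le1$ where $f>0$, and $\rho$ is $1$-Lipschitz. By \cite{CZ,HM},
\begin{equation}\label{hm}
|\rho-r|\le5n,\qquad \rho^2(p)\le2n,\qquad \limsup_{a\to\infty}a^{-n}|B(p,a)|<\infty.
\end{equation}
In particular, functions of polynomial growth lie in $L^2(e^{-f}dv)$. The function $\Lambda$ is increasing, concave and at least $1$, and $\Lambda(as)\le\Lambda(s)+\ln a$ for $a\ge1$. So $r$ and $\rho$ can be interchanged inside $\Lambda$ at the cost of a factor $C$.

We refer to \cite{Gr} for the general properties of $H_f$. Each $\nu_{x,t}$ is a probability measure, and we put $\nu_{x,0}=\delta_x$. From \eqref{sol} we get $\Delta_ff=\frac n2-f$. Thus $f-\frac n2$ is an $L^2$ eigenfunction of the self-adjoint operator $\Delta_f$, and
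\begin{equation}\label{second}
P_t\rho^2(x)=e^{-t}\rho^2(x)+2n(1-e^{-t}).
\end{equation}
Since $Rc+\operatorname{Hess}f\ge\frac12g$, probability measures $\nu,\nu'$ with finite second moments satisfy
\begin{equation}\label{contr}
W_2(P_t^*\nu,P_t^*\nu')\le e^{-t/2}\,W_2(\nu,\nu');
\end{equation}
see \cite{vRS} and, for the weighted case, \cite[Chapter 2]{Wa}. Note also that $W_2^2(\delta_q,\nu)=\int_Md^2(q,y)\,d\nu(y)$.

\section{Moment estimates}
First we show that $\rho^2$ is as convex as $|x|^2$ on $\mathbb R^n$, up to a logarithm.

\begin{lemma}\label{conv}
Let $\sigma:[0,1]\to M$ be a minimizing geodesic from $x$ to $y$, and let $d=d(x,y)$. For every $\theta\in[0,1]$,
\[
\rho^2(\sigma(\theta))\le(1-\theta)\rho^2(x)+\theta\rho^2(y)-\theta(1-\theta)d^2+C\Lambda\big(\rho(x)+\rho(y)\big).
\]
\end{lemma}

\begin{proof}
Put $S=e+\rho(x)+\rho(y)$ and $u(s)=f(\sigma(s))-d^2s^2/4$. By \eqref{hm} we have $d\le CS$, and $\rho\le CS$ on $\sigma$. Hence $|u'|\le CS^2$. By \eqref{sol}, $u''=-Rc(\sigma',\sigma')$. So the second variation formula gives
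\[
-\int_0^1\phi^2u''\,ds\le(n-1)\int_0^1(\phi')^2ds
\]
for every Lipschitz function $\phi$ vanishing at both endpoints.

Let $G(s)=\min\{(1-\theta)s,\theta(1-s)\}$ and $\phi=\sqrt{G+\varepsilon^2}-\varepsilon$, with $\varepsilon=S^{-2}$. Then $G=\phi^2+2\varepsilon\phi$, and
\[
\int_0^1(\phi')^2ds=\frac14\ln\Big(1+\frac{\theta(1-\theta)}{\varepsilon^2}\Big),\qquad\int_0^1|\phi'|\,ds=2\max\phi\le1.
\]
Integrating by parts, we obtain
\begin{align*}
u(\theta)-(1-\theta)u(0)-\theta u(1)&=-\int_0^1Gu''ds=-\int_0^1\phi^2u''ds+2\varepsilon\int_0^1\phi'u'ds\\
&\le\frac{n-1}4\ln(1+S^4)+C\le C\ln S.
\end{align*}
Multiplying by $4$ gives the assertion.
\end{proof}

\begin{lemma}\label{lap}
For $q\in M$ and $w=d^2(q,\cdot)$, we have in the sense of distributions
\begin{equation}\label{evi}
\Delta_fw\le\frac12\big(\rho^2(q)-\rho^2-w\big)+C\Lambda\big(\rho(q)+\rho\big).
\end{equation}
\end{lemma}

\begin{proof}
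Let $y$ lie outside the cut locus of $q$. Let $\sigma:[0,1]\to M$ be the minimizing geodesic from $q$ to $y$, and put $F=f\circ\sigma$. The index form, applied to $s$ times a parallel frame, gives
\begin{align*}
\frac12\Delta w(y)&\le n-\int_0^1s^2Rc(\sigma',\sigma')\,ds=n-\frac{w(y)}6+\int_0^1s^2F''ds\\
&=n-\frac{w(y)}6+F'(1)-2f(y)+2\int_0^1F\,ds.
\end{align*}
Here $F'(1)=\frac12\langle\nabla f,\nabla w\rangle(y)$. Integrating Lemma \ref{conv} in $\theta$ gives
\[
2\int_0^1F\,ds\le f(q)+f(y)-\frac{w(y)}{12}+C\Lambda\big(\rho(q)+\rho(y)\big).
\]
This proves \eqref{evi} at $y$. The cut locus has measure zero. Since $w$ is locally semiconcave, the singular part of $\Delta w$ is nonpositive. So \eqref{evi} holds in the sense of distributions.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
Let $w=d^2(q,\cdot)$ and $\Phi(s)=P_sw(x)$. The function $w$ belongs to $W^{1,2}(e^{-f}dv)$, and the right side of \eqref{evi} belongs to $L^2(e^{-f}dv)$. By completeness, \eqref{evi} can therefore be tested against any nonnegative function in $W^{1,2}(e^{-f}dv)$. We test it against $H_f(x,\cdot,s)$. By \eqref{second} and Jensen's inequality,
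\[
\Phi'(s)+\frac12\Phi(s)\le\frac12\rho^2(q)-\frac12e^{-s}\rho^2(x)+C\Lambda\big(r(q)+e^{-s/2}r(x)\big).
\]
As $s\to0$, the measures $\nu_{x,s}$ tend weakly to $\delta_x$, and their second moments converge by \eqref{second}. Hence $\Phi(s)\to w(x)$. For $s\le t$ we also have
\[
\Lambda\big(r(q)+e^{-s/2}r(x)\big)\le\Lambda\big(r(q)+\theta r(x)\big)+\frac{t-s}2.
\]
Multiply the differential inequality by $e^{-(t-s)/2}$ and integrate over $[0,t]$. Since
\[
\int_0^te^{-\frac{t-s}2}ds=2(1-\theta),\qquad\int_0^te^{-\frac{t-s}2}e^{-s}ds=2\theta(1-\theta),
\]
and $\int_0^te^{-\frac{t-s}2}\frac{t-s}2\,ds\le2(1-\theta)$, we obtain \eqref{mom}.

Next we prove \eqref{track} for $\theta\ge\frac12$. Lemma \ref{conv} and \eqref{hm} give
\[
\rho^2(x_\theta)\le\theta\rho^2(x)-\theta(1-\theta)r^2(x)+C\Lambda(r(x)).
\]
Since $d(x_\theta,x)=(1-\theta)r(x)$, all quadratic terms in $E_\theta(x_\theta,x)$ cancel, and
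\[
E_\theta(x_\theta,x)\le C(1-\theta)\Lambda(r(x)).
\]
Now \eqref{track} follows from \eqref{mom} with $q=x_\theta$.

For $\theta<\frac12$, let $k$ be the first integer with $2^k\theta\ge1$. Put $\theta_j=\min\{2^j\theta,1\}$ and
\[
m_j=\nu_{x_{\theta_j},\,2\ln(\theta_j/\theta)},\qquad0\le j\le k,
\]
where all points $x_{\theta_j}$ lie on the same geodesic. Then $m_0=\delta_{x_\theta}$ and $m_k=\nu_{x,t}$. Apply the case already proved to the point $x_{\theta_{j+1}}$ and the ratio $\theta_j/\theta_{j+1}$, and then apply \eqref{contr} for the time $2\ln(\theta_j/\theta)$. This gives
\[
W_2(m_j,m_{j+1})\le C2^{-j}\sqrt{\Lambda(2^j\theta r(x))}.
\]
The sum over $j$ is at most $C\sqrt{\Lambda(\theta r(x))}$, which completes the proof.
\end{proof}

\section{Triangle comparison}
\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
We may assume $\theta<1$. With $t=-2\ln\theta$, we have
\begin{align*}
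d(x_\theta,y_\theta)&\le W_2(\delta_{x_\theta},\nu_{x,t})+W_2(\nu_{x,t},\nu_{y,t})+W_2(\nu_{y,t},\delta_{y_\theta}),\\
d(q,x_\theta)&\le W_2(\delta_q,\nu_{x,t})+W_2(\nu_{x,t},\delta_{x_\theta}).
\end{align*}
The first line gives \eqref{ca}, by \eqref{track} and \eqref{contr}. The second gives \eqref{cb}, by \eqref{mom} and \eqref{track}.
\end{proof}

As a first consequence, an integral curve of $\nabla f$ on which $R/f$ decays is shadowed by a ray.

\begin{proposition}\label{shadow}
Let $c:[s_0,\infty)\to M$, $s_0\ge1$, be an integral curve of $\nabla f$, reparametrized so that $\rho(c(s))=s$. Suppose that $R\le\eta(s)f$ at $c(s)$, where $\eta\le\frac12$ is nonincreasing and
\[
\delta(s):=\sum_{j\ge0}\sqrt{\eta(2^js)}<\infty.
\]
Then there is a unit speed ray $\gamma$ from $p$ such that, for all $s\ge s_0$,
\[
d(c(s),\gamma(s))\le s\,\delta(s)+C\sqrt{\Lambda(s)}.
\]
The right side is $o(s)$ as $s\to\infty$.
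\end{proposition}

\begin{proof}
Let $s\le s'\le2s$ and $\theta=s/s'$. Since $|\nabla\rho|^2=1-R/f$, we have $d^2(c(s),c(s'))\le(s'-s)^2/(1-\eta(s))$. Therefore
\[
E_\theta(c(s),c(s'))\le\theta(1-\theta)^2(s')^2\frac{\eta(s)}{1-\eta(s)}\le\eta(s)s^2.
\]
By \eqref{cb},
\begin{equation}\label{step}
d\big(c(s),c(s')_\theta\big)\le s\sqrt{\eta(s)}+C\sqrt{\Lambda(s)}.
\end{equation}

Now fix $T>s\ge s_0$, and let $\sigma:[0,T]\to M$ be a minimizing geodesic from $p$ to $c(T)$. Put $u_j=\min\{2^js,T\}$ and $D_j=d(c(u_j),\sigma(u_j))$. Use \eqref{step} for the pair $u_j,u_{j+1}$. Use also \eqref{ca} for the points $c(u_{j+1})$ and $\sigma(u_{j+1})$, with $\theta=u_j/u_{j+1}$. Together they give
\[
\frac{D_j}{u_j}\le\frac{D_{j+1}}{u_{j+1}}+\sqrt{\eta(u_j)}+\frac{C\sqrt{\Lambda(u_j)}}{u_j}.
\]
Since $D_j=0$ once $u_j=T$, summation yields $d(c(s),\sigma(s))\le s\delta(s)+C\sqrt{\Lambda(s)}$ for all $s\in[s_0,T]$. The speed of $\sigma$ tends to $1$ as $T\to\infty$, by \eqref{hm}. So a subsequence of these geodesics converges to the required ray. Finally, $\delta$ is nonincreasing and $\delta(2^js_0)\to0$, which proves the last assertion.
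\end{proof}

\section{The asymptotic cone}
Let $\mathcal R$ be the set of minimizing geodesics $\alpha:[0,\infty)\to M$ from $p$ with constant speed $|\alpha|\ge0$. Initial velocities identify $\mathcal R$ with a closed cone in $T_pM$. For $\alpha,\beta\in\mathcal R$ put
\[
D_s(\alpha,\beta)=\frac{d(\alpha(s),\beta(s))}s.
\]
By \eqref{ca}, for $0<s\le s'$ we have
\[
D_s(\alpha,\beta)\le D_{s'}(\alpha,\beta)+Cs^{-1}\sqrt{\Lambda\big((|\alpha|+|\beta|)s\big)}.
\]
Let first $s'\to\infty$ and then $s\to\infty$. We find that $D=\lim_{s\to\infty}D_s$ exists, and that
\begin{equation}\label{mono}
D_s(\alpha,\beta)\le D(\alpha,\beta)+Cs^{-1}\sqrt{\Lambda\big((|\alpha|+|\beta|)s\big)}.
\end{equation}
Clearly $D$ is a pseudometric. We define $(Z,d_Z)$ as the metric quotient of $(\mathcal R,D)$, and $o$ as the class of the constant geodesic.

\begin{lemma}\label{lsc}
Let $\lambda_i\to\infty$, and let $\alpha_i,\beta_i:[0,\lambda_i]\to M$ be minimizing geodesics from $p$ whose initial velocities converge. Then the limits $\alpha,\beta$ belong to $\mathcal R$, and
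\[
D(\alpha,\beta)\le\liminf_{i\to\infty}\lambda_i^{-1}d(\alpha_i(\lambda_i),\beta_i(\lambda_i)).
\]
The same holds with all limits taken along an ultrafilter.
\end{lemma}

\begin{proof}
Limits of minimizing geodesics are minimizing. Apply \eqref{ca} with $\theta=s/\lambda_i$ and divide by $s$. Then let $i\to\infty$, and afterwards $s\to\infty$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T3}}]
\emph{The law of cosines.} Fix unit speed rays $\gamma_1,\gamma_2$. Denote the left side of \eqref{cos} by $D(a,b)$; we have just seen that this limit exists. The case $ab=0$ is trivial. For $a,b>0$ put
\[
k(a,b)=\frac{a^2+b^2-D^2(a,b)}{2ab}\in[-1,1].
\]
Apply \eqref{cb} with $q=\gamma_1(as)$ and $x=\gamma_2(bs)$, and let $s\to\infty$. By \eqref{hm}, for $0<\theta\le1$,
\[
D^2(a,\theta b)\le\theta D^2(a,b)+(1-\theta)a^2-\theta(1-\theta)b^2.
\]
Here we used that the right side is nonnegative, because $D(a,b)\ge|a-b|$. This inequality says exactly that $k(a,\theta b)\ge k(a,b)$. By symmetry, $k$ is also nonincreasing in $a$. But $k$ is homogeneous of degree zero, so
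\[
k(a,b)=k(\theta a,\theta b)\ge k(a,\theta b)\ge k(a,b).
\]
Hence $k$ is constant, and \eqref{cos} holds with $\angle=\arccos k$.

To check the triangle inequality for $\angle$, suppose that $\angle(\gamma_1,\gamma_2)+\angle(\gamma_2,\gamma_3)<\pi$. Draw the two angles side by side in the plane. The chord between the outer unit vectors meets the middle half-line at some distance $b$ from the origin. The triangle inequality for $D$, through the ray $s\mapsto\gamma_2(bs)$, gives $\angle(\gamma_1,\gamma_3)\le\angle(\gamma_1,\gamma_2)+\angle(\gamma_2,\gamma_3)$. Thus $Z$ is the metric cone over $(\Sigma,\angle)$.

\emph{Completeness.} Let $\alpha_i$ be a $D$-Cauchy sequence. The speeds are bounded, so after passing to a subsequence the initial velocities converge to some $\alpha\in\mathcal R$. Apply \eqref{mono} to $\alpha_i,\alpha_j$, let $j\to\infty$, and then let $s\to\infty$. This gives $D(\alpha_i,\alpha)\le\liminf_jD(\alpha_i,\alpha_j)$. So $Z$ is complete, and hence so is $\Sigma$.

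\emph{Geodesics.} Given $\alpha,\beta\in\mathcal R$, let $y_i$ be a midpoint between $\alpha(i)$ and $\beta(i)$. Minimizing geodesics from $p$ to $y_i$, parametrized on $[0,i]$, subconverge to some $\zeta\in\mathcal R$. By Lemma \ref{lsc}, both $D(\alpha,\zeta)$ and $D(\zeta,\beta)$ are at most $\frac12D(\alpha,\beta)$. A complete space with midpoints is geodesic.

\emph{Blow-down limits.} Let $X$ be an ultralimit of $(M,\lambda_i^{-1}d,p)$. The map $\iota(\alpha)=[\alpha(\lambda_i)]$ is an isometric embedding of $Z$ into $X$. Given $[x_i]\in X$, choose minimizing geodesics $\alpha_i:[0,\lambda_i]\to M$ from $p$ to $x_i$, and let $\pi([x_i])\in Z$ be the class of their ultralimit. By Lemma \ref{lsc}, $\pi$ is independent of all choices and is $1$-Lipschitz. It preserves the distance to the base point, and $\pi\circ\iota$ is the identity.

Finally, by \eqref{ca}, the map $[x_i]\mapsto[(x_i)_\theta]$ is well defined and $\theta$-Lipschitz. It moves each point along a geodesic as $\theta$ varies. So it contracts $X$ to the base point.
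\end{proof}

\section{The heat kernel at infinity}
Let $\beta:[0,\lambda]\to M$ be a minimizing geodesic from $p$ with speed $a$. Let $t\in\mathbb R$ and $e^{-t/2}\le s\le\lambda$. Apply \eqref{track} with $x=\beta(\lambda)$ and $\theta=s/\lambda$, and then apply \eqref{contr} for the time $t+2\ln s$. We get
\begin{equation}\label{cauchy}
W_2\big(\nu_{\beta(\lambda),\,t+2\ln\lambda},\ \nu_{\beta(s),\,t+2\ln s}\big)\le Ce^{-t/2}s^{-1}\sqrt{\Lambda(as)}.
\end{equation}

\begin{proof}[\textbf{Proof of Theorem \ref{T4}}]
\emph{The flows $\nu^z$.} For $\alpha\in\mathcal R$, the estimate \eqref{cauchy} shows that
\[
\nu^\alpha_t:=\lim_{s\to\infty}\nu_{\alpha(s),\,t+2\ln s}
\]
exists in $W_2$, uniformly for bounded $|\alpha|$. In particular it depends continuously on the initial velocity of $\alpha$. By \eqref{contr} it is an eternal flow. Taking $s=e^{-t/2}$ in \eqref{cauchy} gives
\begin{equation}\label{center}
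W_2\big(\nu^\alpha_{-2\ln s},\delta_{\alpha(s)}\big)\le C\sqrt{\Lambda(|\alpha|s)}.
\end{equation}
Hence $e^{t/2}W_2(\nu_t^\alpha,\nu_t^\beta)\to D(\alpha,\beta)$ as $t\to-\infty$. By \eqref{contr} this quantity is nonincreasing in $t$. So $\nu^\alpha=\nu^\beta$ if and only if $D(\alpha,\beta)=0$. This defines $\nu^z$ and proves \eqref{wz}.

\emph{Limits of the kernel.} Let $\lambda_i=e^{t_i/2}\to\infty$, with $r(x_i)/\lambda_i$ bounded. Choose minimizing geodesics $\alpha_i:[0,\lambda_i]\to M$ from $p$ to $x_i$. A subsequence converges to some $\alpha\in\mathcal R$. Apply \eqref{cauchy} to $\alpha_i$ with $s$ fixed, let $i\to\infty$, and then let $s\to\infty$. We obtain
\begin{equation}\label{lim}
\nu_{x_i,t_i+t}\longrightarrow\nu^\alpha_t\qquad\text{in }W_2,\text{ for every }t.
\end{equation}
Conversely, each $\nu^\alpha$ is such a limit by construction.

\emph{Existence of $m$.} Let $(\nu_t)$ be an eternal flow. Each $\nu_t$ is absolutely continuous, so it gives no mass to the cut locus of $p$. For $s>1$ and $x$ outside the cut locus, let $V_s(x)\in T_pM$ be the initial velocity of the minimizing geodesic from $p$ to $x$ parametrized on $[0,s]$. Let $m_s$ be the image of $\nu_{-2\ln s}$ under $V_s$. Then
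\begin{equation}\label{rep}
\nu_t=\int_{T_pM}\nu_{\exp_p(sV),\,t+2\ln s}\,dm_s(V)\qquad\text{for }t>-2\ln s.
\end{equation}
Take $t=0$. By \eqref{track} and Chebyshev's inequality, when $|V|$ is large the integrand gives mass at least $\frac12$ to $M\setminus B(p,|V|/2)$. Hence, for large $a$,
\[
m_s\{|V|\ge a\}\le2\nu_0\big(M\setminus B(p,a/2)\big).
\]
So the family $(m_s)$ is tight. Let $m$ be a weak limit along a sequence $s_i\to\infty$. It is supported on $\mathcal R$, because $m_s$ is supported on the closed set of velocities that minimize up to time $s$. By \eqref{lim}, the integrands in \eqref{rep} converge along every convergent sequence of such velocities. We may therefore pass to the limit and get $\nu_t=\int\nu_t^\alpha\,dm(\alpha)$. Now push $m$ forward to $Z$.

\emph{Uniqueness of $m$.} Suppose that $\nu_t=\int_Z\nu_t^z\,dm(z)$. Choose $z$ with law $m$, and then $y$ with law $\nu^z_{-2\ln s}$. Then $y$ has law $\nu_{-2\ln s}$. By \eqref{contr},
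\[
W_2(\nu_{y,t+2\ln s},\nu^z_t)\le e^{-t/2}s^{-1}\,W_2(\delta_y,\nu^z_{-2\ln s}).
\]
By \eqref{center}, the right side tends to zero in probability as $s\to\infty$. So the law of $\nu_t^z$ under $m$ is the limit of the law of $\nu_{y,t+2\ln s}$ under $\nu_{-2\ln s}$. The latter depends only on the flow $(\nu_t)$. The $\sigma$-algebras generated by the maps $z\mapsto\nu^z_t$ increase as $t\to-\infty$, so these laws determine $m$.
\end{proof}

\section{Uniqueness: Part A}\label{sA}
In this section we prove Theorem \ref{T5}. Let $\Psi_\lambda$ be the flow of $\nabla f$ at time $2\ln\lambda$, and set
\[
g_\lambda=\lambda^{-2}\Psi_\lambda^*g,\qquad\rho_\lambda=\lambda^{-1}\rho\circ\Psi_\lambda.
\]
Then $g_\lambda$ is the associated Ricci flow at time $1-\lambda^{-2}$. From \eqref{sol},
\begin{equation}\label{ode}
\partial_\lambda\rho_\lambda^2=-8\lambda^{-3}R\circ\Psi_\lambda,\qquad\partial_\lambda dv_{g_\lambda}=-2\lambda^{-1}(R\circ\Psi_\lambda)\,dv_{g_\lambda}.
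\end{equation}
In particular $\rho_\lambda$ decreases to a limit $\rho_\infty$.

Let $\mathfrak r(y)$ be the supremum of those $s$ for which $|Rm|\le s^{-2}$ on $B(y,s)$. We use two results of Li--Wang, neither of which assumes a curvature bound.
\begin{enumerate}
\item[(i)] The integral estimate for the curvature radius in \cite{LW2}: for $0<\varepsilon<1$ and $a\ge1$,
\[
\int_{B(p,a)}\mathfrak r^{-4+2\varepsilon}dv\le C(n,\boldsymbol\mu,\varepsilon)\,a^{n-2+2\varepsilon}.
\]
We only need the consequence that $|\{\mathfrak r<L\}\cap B(p,a)|=o(a^n)$ for each fixed $L$.
\item[(ii)] No local collapsing \cite{LW1} combined with pseudolocality \cite{LW1,LW2}: there is $\kappa=\kappa(n,\boldsymbol\mu)>0$ such that $\mathfrak r(y)\ge L\ge\kappa^{-1}$ implies $|Rm_{g_\lambda}|\le(\kappa L)^{-2}$ on $B(y,1)$ for all $\lambda\ge1$.
\end{enumerate}

Let $\Omega$ be the set of $x\in M$ such that $\rho_\infty(x)>0$ and $|Rm_{g_\lambda}|$ is bounded near $x$ uniformly in $\lambda\ge1$. By \eqref{ode}, $\rho_\lambda$ converges uniformly near such a point. So $\Omega$ is open, and it is invariant under every $\Psi_\lambda$. By Shi's local derivative estimates, $g_\lambda$ converges smoothly on compact subsets of $\Omega$ to a metric $g_\infty$. We denote its volume measure by $v_\infty$. Note that
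\begin{equation}\label{scale}
\Psi_\lambda^*g_\infty=\lambda^2g_\infty,\qquad\rho_\infty\circ\Psi_\lambda=\lambda\rho_\infty.
\end{equation}

\begin{lemma}\label{vol}
For every $a>0$,
\[
\lim_{\lambda\to\infty}\lambda^{-n}|B(p,a\lambda)|=v_\infty\big(\Omega\cap\{\rho_\infty<a\}\big)<\infty.
\]
\end{lemma}

\begin{proof}
Denote the right side by $V(a)$. By \eqref{scale}, $V(a)=a^nV(1)$. If $K\subset\Omega\cap\{\rho_\infty<a\}$ is compact, then $\Psi_\lambda(K)\subset B(p,a\lambda)$ for large $\lambda$, and $\lambda^{-n}|\Psi_\lambda(K)|\to v_\infty(K)$. Hence
\[
V(a)\le\liminf_{\lambda\to\infty}\lambda^{-n}|B(p,a\lambda)|,
\]
and this is finite by \eqref{hm}.

For the reverse inequality, fix a large $L$ and let
\[
U=\{y\in B(p,a\lambda):\ \mathfrak r(y)\ge L,\ \rho(y)\ge1\}.
\]
By (i), $|B(p,a\lambda)\setminus U|=o(\lambda^n)$. By (ii), $R\circ\Psi_s\le C(\kappa Ls)^{-2}$ on $U$ for all $s\ge1$. Integrating \eqref{ode}, we find on $U$ that
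\[
\rho_\infty^2\ge1-C(\kappa L)^{-2}>0,\qquad dv_\infty\ge e^{-C(\kappa L)^{-2}}dv.
\]
Thus $U\subset\Omega\cap\{\rho_\infty<a\lambda+6n\}$, and
\[
|U|\le e^{C(\kappa L)^{-2}}(a\lambda+6n)^nV(1).
\]
Divide by $\lambda^n$, let $\lambda\to\infty$, and then let $L\to\infty$.
\end{proof}

The next lemma controls distances, including those realized by geodesics that leave $\Omega$. This is where the comparison theorem enters.

\begin{lemma}\label{emb}
There is an injective open local isometry $j:(\Omega,g_\infty)\to Z$ with $j(\Psi_\lambda x)=\lambda j(x)$ and $d_Z(o,j(x))=\rho_\infty(x)$, such that
\[
\lambda^{-1}d(\Psi_\lambda x,\Psi_\lambda y)\longrightarrow d_Z(j(x),j(y))
\]
locally uniformly on $\Omega\times\Omega$.
\end{lemma}

\begin{proof}
Fix $x\in\Omega$. Along its flow line we have $\rho(\Psi_\lambda x)=\lambda(\rho_\infty(x)+o(1))$ and $R/f=O(\lambda^{-4})$. By Proposition \ref{shadow}, there is $\alpha\in\mathcal R$ of speed $\rho_\infty(x)$ with $d(\Psi_\lambda x,\alpha(\lambda))=o(\lambda)$. This property determines the class of $\alpha$ in $Z$, which we call $j(x)$. The two identities and the pointwise convergence follow.

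The function $\lambda^{-1}d(\Psi_\lambda x,\Psi_\lambda y)$ is the distance $d_{g_\lambda}(x,y)$ in $(M,g_\lambda)$. These functions are locally equicontinuous on $\Omega\times\Omega$, because $g_\lambda$ converges there. So the convergence is locally uniform.

Choose $\varepsilon>0$ so that the closed $g_\infty$-ball $B$ of radius $4\varepsilon$ about $x$ is compact in $\Omega$. For large $\lambda$, every curve from $x$ that leaves $B$ has $g_\lambda$-length at least $3\varepsilon$. It follows that $d_{g_\lambda}\to d_{g_\infty}$ on the $\varepsilon$-ball about $x$, and that $j(y)\ne j(x)$ for $y\ne x$. So $j$ is an injective local isometry.

Finally, suppose that $\beta\in\mathcal R$ is at distance less than $\varepsilon$ from $j(x)$. Then $\Psi_\lambda^{-1}\beta(\lambda)\in B$ for large $\lambda$. A subsequence of these points converges to some $y\in B$, and $j(y)$ is the class of $\beta$. Hence $j(B)$ contains the $\varepsilon$-ball about $j(x)$. Since $\varepsilon$ can be taken arbitrarily small, $j$ is open.
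\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T5}}]
By Lemma \ref{vol}, $\Omega$ is nonempty. Put $Z_{\rm reg}=j(\Omega)$, and carry $g_\infty$ and $v_\infty$ over to it.

Given $a,\varepsilon>0$, choose a compact set $K\subset\Omega\cap\{\rho_\infty<a\}$ that contains all but $\varepsilon$ of the $v_\infty$-measure of this set. Consider the map $\Psi_\lambda\circ j^{-1}$ from $j(K)$ to $(M,\lambda^{-1}d,\lambda^{-n}dv)$. By Lemma \ref{emb}, its distortion of mutual distances, and of distances to the base point, tends to zero. The pulled back metrics and volume forms converge smoothly. By Lemma \ref{vol}, for large $\lambda$ its image contains all but $2\varepsilon$ of the rescaled volume of $B(p,a\lambda)$. Since $a$ and $\varepsilon$ are arbitrary, this gives pointed measured Gromov convergence.
\end{proof}

\section{Uniqueness: Part B}
\begin{proof}[\textbf{Proof of Theorem \ref{T6}}]
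Clearly (c) implies (a). If (a) holds, then by Theorem \ref{T3} the complete space $Z$ embeds isometrically in a proper space. So $\Sigma$ is compact, which is (b).

Assume (b). Then $Z$ is proper. Since $\eta$ is nonincreasing, the integral condition implies that $\eta(s)\to0$ and $\delta(s)=\sum_j\sqrt{\eta(2^js)}\to0$ as $s\to\infty$. In particular, $|\nabla\rho|^2\ge\frac12$ outside a compact set. So the forward integral curve of $\nabla f$ through any distant point $x$ goes to infinity. Proposition \ref{shadow} and \eqref{hm} give a unit speed ray $\gamma$, depending on $x$, such that
\begin{equation}\label{dense}
d\big(x,\gamma(r(x))\big)=o(r(x))\qquad\text{uniformly as }r(x)\to\infty.
\end{equation}

Fix $a,\varepsilon>0$. Choose rays $\gamma_1,\dots,\gamma_k$ that form an $\varepsilon$-net of $\Sigma$. The points $s\gamma_i$ with $0\le s\le a$ form an $\varepsilon a$-dense subset $Y$ of the $a$-ball of $Z$. Send $s\gamma_i$ to $\gamma_i(\lambda s)\in(M,\lambda^{-1}d)$. Since only finitely many rays are involved, \eqref{cos} shows that the distortion of this map tends to zero.

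Every unit speed ray $\gamma$ is at angle at most $\varepsilon$ from some $\gamma_i$. By \eqref{mono},
\[
d(\gamma(s),\gamma_i(s))\le\varepsilon s+C\sqrt{\Lambda(2s)}\qquad\text{for all }s>0.
\]
Together with \eqref{dense}, this shows that the image of $Y$ is $2\varepsilon a$-dense in the $a$-ball of $(M,\lambda^{-1}d)$ for large $\lambda$. As $a$ and $\varepsilon$ are arbitrary, (c) follows.
\end{proof}

\section{Scalar curvature along geodesics}
\begin{proof}[\textbf{Proof of Theorem \ref{T7}}]
Put $F(u)=f(\gamma(u))$ and $h(u)=F(u)-u^2/4$. Since $R=f-|\nabla f|^2$,
\[
R(\gamma(u))\le F-(F')^2\le F-uF'+\frac{u^2}4=-u^2\Big(\frac hu\Big)'.
\]
Divide by $u^2$ and integrate over $[s,2s]$. This gives
\[
\frac1{4s^2}\int_s^{2s}R(\gamma(u))\,du\le\frac1s\Big(h(s)-\frac12h(2s)\Big).
\]
Lemma \ref{conv}, applied to $\gamma$ with $\theta=\frac12$, gives
\[
h(s)-\frac12h(2s)\le\frac12f(p)+C\Lambda(s).
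\]
Since $f(p)\le\frac n2$, the proof is complete.
\end{proof}

\end{document}
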